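# On the quantum phase transition in the coupled-dimer model of CaCuGe₂O₆

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-dimensional spin-1/2 model proposed for CaCuGe₂O₆, in which ferromagnetic chains are joined by antiferromagnetic dimer bonds. We prove that, for sufficiently strong chains, the ground state has a spontaneous stripe magnetization close to saturation and no spin gap. This establishes the existence of a quantum phase transition on the ferromagnetic side of the model, which was known from Quantum Monte Carlo simulations. The proof uses random loops and needs no reflection positivity.

---

Coupled-dimer magnets offer some of the simplest quantum phase transitions. In TlCuCl₃, for example, pressure strengthens the interdimer exchange until the spin gap closes and magnetic order sets in [1].

CaCuGe₂O₆ has a gapped singlet ground state [2]. Valentí, Saha-Dasgupta and Gros [3] traced it to third-neighbor dimers, $J_3\approx67$ K, joined by ferromagnetic zigzag chains, $J_1\approx-0.2J_3$. Their Quantum Monte Carlo (QMC) study placed critical points of this model at $J_1\simeq0.55J_3$ and $J_1\simeq-0.9J_3$. Later simulations gave $-0.93J_3$ for the second point and found stripe order beyond it [4].

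To our knowledge, the existence of this ordered phase has not been proved. The gaplessness of decoupled chains does not settle the matter, since an arbitrarily weak coupling could open a gap. The classical proofs of order [5] use reflection positivity, which fails for the quantum ferromagnet [6]. The recent results for the spin-1/2 square lattice [7] and for perturbed antiferromagnets [8] also start from a reflection-positive model. The closest earlier work is the proof of low-temperature magnetization for the pure ferromagnet in dimensions $d\ge3$ [9]. It has no antiferromagnetic bonds and relies on transience in space.

In this letter we prove that the ordered phase exists. We (i) extend the pin method of Ref. [9] to antiferromagnetic bonds and to test points at different times, and (ii) show that the resulting random walk is transient in two space dimensions plus imaginary time. The pin test, the determinant identity and the induction on pins are ideas of Ref. [9]. We prove the versions needed here. Step (ii) is the main new ingredient.

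**Lattice and model**.- As a graph, the model of Ref. [3] is a honeycomb lattice. We label its sites by $(x,y)\in\mathbb Z^2$. Chain bonds join $(x,y)$ to $(x+1,y)$, and dimer bonds join $(x,y)$ to $(x,y+1)$ when $x+y$ is even. On an $L\times L$ torus with $L\ge4$ even, let

$$H=J_3\sum_{\rm dimers}\mathbf S_i\cdot\mathbf S_j+J_1\sum_{\rm chains}\mathbf S_i\cdot\mathbf S_j,\qquad M=\sum_{x,y}(-1)^yS^z_{x,y},$$

with $J_1<0<J_3$. The ground state is a unique singlet [10]. Let $\Delta_L$ be the gap to the lowest triplet. The spontaneous stripe magnetization is

$$m_s=\lim_{h\downarrow0}\liminf_{L\to\infty}L^{-2}\langle M\rangle_h ,$$

where $\langle\cdot\rangle_h$ is a ground state of $H-hM$.

**Theorem.** *There are absolute constants $\eta_0>0$ and $C$ such that, whenever $\eta=J_3/|J_1|\le\eta_0$,*

$$m_s\ge\tfrac12-\eta^{1/100},\qquad \Delta_L\le C\,(J_3|J_1|/L)^{1/2}.$$

**Corollary.** *The model has a quantum phase transition at a finite, nonzero ratio $|J_1|/J_3$. For small ratios it is uniformly gapped with $m_s=0$. For large ratios it is gapless with $m_s>0$.*

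Below, $C$ and $c$ denote positive absolute constants, and $\eta$ is sufficiently small.

**Loop representation**.- Set $|J_1|=2$ and rotate the spins of the odd chains by $\pi$ about the spin $y$ axis. Then $M=\sum S^z$ and, up to a constant,

$$H=-\sum_{\rm chains}\mathsf P-\eta\sum_{\rm dimers}\mathsf K .$$

Here $\mathsf P$ exchanges two spins, and $\mathsf K=|\Phi\rangle\langle\Phi|$ with $\Phi=\,\uparrow\uparrow+\downarrow\downarrow$.

We use a discrete version of the standard loop expansion [11]. Divide imaginary time into steps $\delta$, with $1/\delta$ an integer. Each step has three layers of gates: the chain bonds with even $x$, those with odd $x$, and the dimers. The gates are $(1-q)+q\mathsf P$ with $q=\delta$, and $(1-q)+q\mathsf K$ with $q=\eta\delta$.

A gate is a *vertex*. The piece of a site's world line between consecutive layers is a *leg*, and all legs between two given consecutive layers form a *level*. Orient the legs forward in time on even chains and backward on odd chains. Every vertex then has one incoming and one outgoing leg on each of its two sites.

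Give each vertex $v$ an independent coin, *active* with probability $q_v$ and *idle* otherwise. An incoming leg continues on the same site if the coin is idle, and on the other site if it is active. This groups the legs into oriented loops, along which the spin is constant.

Fix a finite space-time box, and let $E_0$ consist of all legs outside it. For a set $E\supseteq E_0$ of *pins*, let $\nu_E$ be the number of loops avoiding $E$, and $B_E$ their union. We call the legs of $B_E$ *holes*. Let $\mathbf P_E$ be the coin law reweighted by $2^{\nu_E}$. It describes the system with spin up imposed on $E$, so that

$$\langle 2S^z_u\rangle=1-\mathbf P_E(u\in B_E).\tag{1}$$

Flipping one coin changes $\nu_E$ by at most one. Hence, given all other coins,

$$q_v/2\le\mathbf P_E(v\text{ active}\mid\text{rest})\le2q_v.\tag{2}$$

We use the scales

$$n=\lfloor\eta^{-1/29}\rfloor,\quad \tau=n^{16},\quad w=n^{14},\quad W=n^{12},\quad g=\lceil\log^2n\rceil,$$

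together with $p=n^{-1/3}$, $k=150$ and $\delta\le n^{-100}$. Thus $n/2\le\eta w\tau\le n$.

A leg at $(x,y,t)$ belongs to the *cell* $(\lfloor x/w\rfloor,y,\lfloor t/\tau\rfloor)\in\mathbb Z^3$. Distances between cells are in the sup norm. We write $b^+$ and $b^{++}$ for the unions of cells within distance 10 and 11 of $b$. A vertex is in such a block if one of its legs is. A *window* is a time interval $[jg,(j+1)g)$ with $j$ an integer.

A finite set $\mathcal S$ of cells is *sparse* if, for every $b\in\mathcal S$ and $j\ge0$, at most $2^j$ of its cells lie at distance less than $40\cdot20^j$ from $b$. A set of legs is *admissible* if it equals $\bigcup_{b\in\mathcal S}T_b$, where $\mathcal S$ is sparse and each $T_b$ consists of at most $k$ legs of a single level in $b^{++}$.

**Proposition.** *For every box, every $E\supseteq E_0$ and every admissible $T$,*

$$\mathbf P_E(T\subseteq B_E)\le p^{|T|}.\tag{3}$$

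We prove this by induction on the finite number of legs outside $E$. The claim is trivial if $T$ is empty or meets $E$. Otherwise put $m=|T|$ and $E'=E\cup T$. We may assume (3) for $E'$ and all admissible sets.

**Effective random walk**.- For a pin $i\in E'$, let $\sigma(i)$ be the next pin of $E'$ along its loop. Define the mean return probability

$$r=\frac1m\sum_{i\in T}\mathbf P_{E'}(\sigma(i)\in T).$$

**Lemma 1.** $\mathbf P_E(T\subseteq B_E)\le(2r)^m$.

*Proof.* A real polynomial is *stable* if it has no zero with all variables in the open upper half-plane. We use three facts from Ref. [12].

- For a stable multiaffine polynomial, any convex combination with the polynomial obtained by transposing two variables is stable.
- Setting a variable to zero, or differentiating in a direction with nonnegative components, gives a stable polynomial or zero.
- A random set with a stable generating polynomial is negatively associated.

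Consider the vertices touching the box. To one with incoming legs $a,b$ and idle continuations $a',b'$, assign the stable polynomial

$$(1-q)(s_a+t_{a'})(s_b+t_{b'})+q(s_a+t_{b'})(s_b+t_{a'}).$$

Multiply these polynomials. For each leg $e\notin E'$, apply $\partial_{s_e}+\partial_{t_e}$ and set $s_e=t_e=0$. This operation turns $(s_a+t_e)(s_e+t_b)$ into $s_a+t_b$, and a closed loop $s_e+t_e$ into 2.

The result is therefore proportional to $\mathbf E_{E'}\prod_i(s_i+t_{\sigma(i)})$, where $i$ runs over the pins entering these vertices. Differentiate in $s_i$ for $i\notin T$, and set $s_i=0$ for $i\in T$. This shows that the random set $\sigma(T)$ has a stable generating polynomial. Negative association and the arithmetic-geometric mean inequality give

$$\mathbf P_{E'}(\sigma(T)=T)\le\prod_{j\in T}\mathbf P_{E'}(j\in\sigma(T))\le r^m.$$

Finally, $T\subseteq B_E$ implies $\sigma(T)=T$, and $\nu_{E'}\le\nu_E\le\nu_{E'}+m$. Changing from $\mathbf P_{E'}$ to $\mathbf P_E$ thus costs at most $2^m$. ∎

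It remains to prove $r\le p/2$. From now on, probabilities refer to $\mathbf P_{E'}$.

Reveal $B=B_{E'}$ and the coins at all vertices touching it. Let $U$ be the set of all other legs. A vertex is *free* if its four legs lie in $U$, and *mixed* if exactly two do.

Define a Markov chain $Q$ on $U$ as follows. At a mixed vertex it takes the only available continuation. At a free vertex it changes site with probability $q_v$, using fresh randomness each time. The chain ignores the pins and is doubly stochastic.

Let $F(e)$ be the probability that the chain started at $e$ visits $T$, with $F=1$ on $T$. Then $F=QF$ outside $T$. At a free vertex, let $D_v$ be the difference of $F$ on the two outgoing legs. If $e$ enters this vertex and $e^\circ$ is its idle continuation, then

$$QF(e)=F(e^\circ)\pm q_vD_v.\tag{4}$$

We call $q_vD_v^2$ the *energy* of $v$.

**Lemma 2.** *The function $F$ tends to zero at infinity, and*

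$$mr\le\mathbf E\sum_{i\in T}QF(i),\qquad \mathcal E:=\sum_{v\ \rm free}q_vD_v^2\le2m.$$

*Proof.* Given the revealed data, the free coins have their independent law conditioned on the event $\mathcal N$ that no loop in $U$ avoids $E'$.

Fix $i\in T$ and put $V=U\setminus E'$, a finite set. Define vectors in $\mathbb R^{V\cup\{*\}}$ by letting $\kappa(e)$ be the unit vector at $e$ for $e\in V$, the unit vector at $*$ for $e\in T$, and zero for $e\in E$. Write $e^+$ for the successor of $e$. Form the square matrix with rows $\kappa(e)-\kappa(e^+)$ for $e\in V$, and last row $\kappa(i^+)$:

$$\mathsf M=\begin{pmatrix}I-\mathsf S&-\mathsf b\\ \mathsf a&\mathsf d\end{pmatrix}.$$

Outside $\mathcal N$, the rows belonging to an unpinned loop sum to zero. On $\mathcal N$, the matrix $\mathsf S$ is nilpotent. Hence

$$\det(I-\mathsf S)=1_{\mathcal N},\qquad\det\mathsf M=1_{\mathcal N}1_{\{\sigma(i)\in T\}}.$$

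Each coin enters these matrices through a rank-one term, so both determinants are affine in each coin. Their expectations under independent coins are therefore the determinants of the mean matrices (see also Ref. [13]). The conditional probability of $\sigma(i)\in T$ is their ratio,

$$\bar{\mathsf d}+\bar{\mathsf a}(I-\bar{\mathsf S})^{-1}\bar{\mathsf b}.$$

This is the probability that the first pin met by $Q$ after $i$ lies in $T$. It is at most $QF(i)$.

Now let $F_R$ be the version of $F$ with killing outside a large box of size $R$. Double stochasticity gives

$$\sum_{e,e'}Q(e,e')\,[F_R(e)-F_R(e')]^2=2\sum_eF_R(e)\,(F_R-QF_R)(e)\le2m.$$

A free vertex contributes at least $2q_v(1-q_v)$ times the squared difference of $F_R$ on its outgoing legs. Letting $R\to\infty$ proves $\mathcal E\le2m$.

Apart from a finite set, $Q$ is a periodic walk on a connected three-dimensional periodic graph. Sobolev's inequality and $0\le F_R\le1$ therefore bound $F_R$ in $\ell^6$, uniformly in $R$. Thus $F\in\ell^6$, and $F$ tends to zero. ∎

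**Good and bad cells**.- Call an active mixed dimer vertex a *turning point*. Away from turning points, the legs of $U$ on a chain join into *threads*. A thread takes the forced continuation at mixed vertices and the idle continuation at free ones. Threads keep their order along the chain, and a thread moves only when a hole passes it.

A cell $b$ is *good* if the following hold in $b^+$. Otherwise it is *bad*.

- **(G1)** There are at most $C_0n$ turning points, where $C_0=10^5$.
- **(G2)** On every level, each interval of $n^2$ sites of a chain contains at most $n^2/8$ holes.
- **(G3)** Between any two levels, the net number of holes carried across any chain bond is at most $4W$ in absolute value.
- **(G4)** Suppose two threads are consecutive at the start of a window, and no turning point occurs within $5g^2$ sites of the left one during it. Then both stay within $k$ sites of their starting positions, and they are adjacent for at least one unit of time.

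Cells far from the box are good, so only finitely many cells are bad. A *cluster* is a component of the bad cells, where cells at distance one are connected. Put $\rho_z=0$ if $z$ is good. Otherwise let $\rho_z$ be one plus the diameter of the cluster of $z$.

**Lemma 3.** *With $R_j=5\cdot20^j$,*

$$\mathbf P(\rho_z\ge1)\le n^{-4},\qquad \mathbf P(\rho_z>4R_j+1)\le(Cn^{-4})^{2^j}.\tag{5}$$

*Proof.* A *line* is the trajectory of a spin along its chain under the chain coins alone. Along a line, the property of being a hole changes only at turning points.

Fix a word of length $\ell$ in the adjacent transpositions of $4k+1$ sites whose initial segments give all permutations. A *shuffle* of an interval $I$ of $4k+1$ sites is a period of $2\ell+1$ time units with the following pattern. The chain bonds meeting $I$ carry exactly $\ell$ active coins. The $j$th occurs during time unit $2j$, on the bond named by the $j$th letter. During a shuffle, every arrangement of the lines in $I$ lasts at least one unit of time.

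Consider the following conditions in $b^{++}$.

- **(H)** At the start of each window, every interval of $5g^2$ sites contains fewer than $k$ holes.
- **(P1)** At most $C_0n$ dimer coins are active, and each chain bond has at most $4g$ active coins per window.
- **(P2)** No time-ordered sequence of active coins crosses $g^2$ consecutive bonds within a window.
- **(P3)** Every interval of $4k+1$ sites is shuffled in every window.
- **(P4)** Take any stretch of $W$ consecutive chain bonds. Mark or unmark each line arbitrarily when it enters the stretch, initially or through an end, and when it passes an active dimer vertex. The total signed number $X$ of jumps of marked lines on these bonds, up to any level, satisfies $|X|\le5W^2/4$.

*These conditions imply that $b$ is good.* Condition (G1) follows from (P1). By (H), (P1) and (P2), an interval of $n^2$ sites contains at most $Cn^2/g^2+C_0n$ holes, which gives (G2).

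The net hole transfers across two bonds of a stretch differ by at most $W+C_0n$. By (P4), their average over the stretch is at most $5W/2$ in absolute value. This gives (G3).

For (G4), let the threads start at $x<x'$. By (H), $x'-x\le k$. By (H) and (P2), fewer than $k$ hole lines visit $I=[x-2k,x+2k]$ during the window. Each displaces a thread by at most one net step, so both threads move by less than $k$ and stay in $I$. At one stage of the shuffle, all holes of $I$ are at its right end. The two threads are then adjacent.

*The conditions (P1)–(P4) rarely fail.* Condition on the coins outside $b^{++}$. By (2), the remaining coins are dominated by independent ones with parameters $2q_v$. So (P1) and (P2) fail with probability at most $n^Ce^{-cg}$. For (P2), a given sequence of $g^2$ bonds is crossed in a given window with probability at most $(3g)^{g^2}/(g^2)!$.

Given all other coins, a shuffle in a prescribed period has probability at least $c$, uniformly in $\delta$. Indeed, it has such a probability for independent coins, and $j$ active coins change the weight by a factor between $2^{-j}$ and $2^j$. A window contains $cg$ disjoint periods, so (P3) also fails with probability at most $n^Ce^{-cg}$.

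For (P4), condition on all coins except those on the $W$ bonds within $b^{++}$. This fixes the number $a$ of marking choices, and (P1) requires $a\le C\tau$. Every loop affected by the remaining coins contains one of the $a$ corresponding pieces of line. Their conditional law therefore has density at most $2^a$ relative to independent coins.

Fix a marking, and let $\phi(x)$ indicate a marked line at $x$. For independent coins, $X$ is a martingale plus $\delta\sum[\phi(x)-\phi(x+1)]$, summed over the vertices of the stretch. In each time step the sum over bonds telescopes, up to twice the number of active coins in the first layer. On (P1), this drift is therefore at most $24\tau\ll W^2$ in absolute value.

The martingale has increments at most one and total conditional variance at most $23W\tau$. By Freedman's inequality [14], its modulus reaches $W^2$ with probability at most $2e^{-W^3/(50\tau)}$. Since $W^3/\tau=n^{20}$, this beats the factor $4^a\le e^{Cn^{16}}$ from the density and the union over markings.

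Thus some condition (P1)–(P4) fails with conditional probability at most $n^{-10}$. These bounds multiply over a sparse set, because its blocks involve disjoint sets of coins.

*Condition (H) rarely fails.* A failure supplies $k$ holes on one level, chosen in at most $Cn^{30}(5g^2)^k$ ways. The choices for the cells of a sparse set $\mathcal S$ form an admissible set. By the induction hypothesis, (H) fails throughout $\mathcal S$ with probability at most

$$[Cn^{30}(5g^2p)^k]^{|\mathcal S|}\le n^{-10|\mathcal S|}.$$

If all cells of $\mathcal S$ are bad, at least half of them fail (H), or at least half fail one of (P1)–(P4). Hence

$$\mathbf P(\text{all cells of }\mathcal S\text{ are bad})\le n^{-4|\mathcal S|}.\tag{6}$$

*Large clusters contain large sparse sets.* We use a tree construction as in Ref. [15]. Suppose a cluster joins the ball of radius $R_j$ about $z$ to the exterior of the ball of radius $2R_j$. It meets the spheres of radii $6R_j/5$ and $9R_j/5$. Cover each sphere by $C$ balls of radius $R_{j-1}$ centered on it. The cluster then makes the same kind of crossing at scale $j-1$ around one center on each sphere.

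Iterate, and select one bad cell in each ball at scale zero. This yields $2^j$ bad cells, in at most $C^{2^j}$ ways. The descendants of a center at scale $l$ lie within $2R_l$ of it. Cells whose branches separate at scale $l$ are therefore at least $8R_{l-1}=40\cdot20^{l-1}$ apart. The selected set is sparse, and (6) gives (5). ∎

**Return probability**.- Call a leg $u\in U$ *clean* if the rectangle on its chain of half-width $8W$, extending a time $5\tau$ ahead of $u$ in the direction of its orientation, contains no turning point and no leg of $T$ on a level beyond that of $u$.

Let $\mathcal E_b$ be the energy in $b^+$, and put $\theta_b=Cn^{-1/2}\mathcal E_b^{1/2}$. By Lemma 2,

$$\sum_b\theta_b^2\le Cm/n.\tag{7}$$

**Lemma 4.** *Every good cell $b$ contains a clean leg. The values of $QF$ at any two clean legs in cells within distance one of $b$ differ by at most $\theta_b$.*

*Proof.* The block $b^+$ contains at most $Cn$ turning points and legs of $T$. On a given chain and level, they exclude at most $CnW\ll w$ positions. By (G2), every level of every cell within distance two of $b$ therefore contains a clean leg.

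*Step 1: comparison in space.* Each time row of cells in $b^+$ contains at least $\tau/(2g)$ windows with no turning point and no leg of $T$ in $b^+$. One of them has energy at most $2g\mathcal E_b/\tau$. We call it *calm*. Using such a window to compare neighbors that are only intermittently connected resembles the time averaging of Ref. [16].

Consider the threads of one chain that start the calm window within four cell widths of $b$. Let $e_j$ be the energy of the free vertices on thread $j$ in this window. By (4) and Cauchy–Schwarz, $F$ varies along that thread by at most $(3ge_j)^{1/2}$.

By (G4), the free vertices shared by threads $j$ and $j+1$ have total $q_v$ at least one. One of them has $|D_v|\le e_j^{1/2}$. Each vertex lies on two threads, so summing over at most $9w$ threads bounds the oscillation of $F$ by

$$Cg^{1/2}\sum_je_j^{1/2}\le Cg\,(w\mathcal E_b/\tau)^{1/2}=Cgn^{-1}\mathcal E_b^{1/2}.$$

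By (G2), the free dimer vertices between two neighboring chains, in this window and in the column of $b$, have total $q_v$ at least $\eta gw/4$. One of them satisfies

$$D_v^2\le8\mathcal E_b/(\eta w\tau)\le16\mathcal E_b/n.$$

Consequently, in a calm window, $F$ is constant up to $Cn^{-1/2}\mathcal E_b^{1/2}$ on the legs of $U$ within three cell widths of $b$, on its own chain and the two adjacent chains.

*Step 2: comparison in time.* Let $u$ be a clean leg in a cell within distance two of $b$, and fix a level at most $5\tau$ ahead of it. We claim that $QF(u)$ lies within $Cn^{-1/2}\mathcal E_b^{1/2}$ of an average of $F$ over legs of $U$ on that level in the rectangle of $u$.

Number the nearby threads from $-W$ to $W$, with $u$ on thread 0. The signed number of legs of $U$ between a thread and a fixed bond next to $u$ changes only when a hole crosses that bond. By (G3), its modulus stays at most $5W+1$. By (G2), these threads therefore stay inside the rectangle.

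Run the walk from $u$ with its dimer jumps suppressed. Stop it at the chosen level or upon reaching thread $\pm W$. By (4), $QF(u)$ differs from the mean of $F$ at the stopping leg by at most the mean of $\sum q_v|D_v|$ over the free dimer vertices visited. By Cauchy–Schwarz, this is at most

$$(6\eta\tau\mathcal E_b)^{1/2}\le Cn^{-13/2}\mathcal E_b^{1/2}.$$

To bound the probability of stopping early, we use exponential weights [17]. Let $\mu(j)$ be the distribution of the surviving walk over the threads. Weight it by $e^{\lambda j}$, with $|\lambda|=\tau^{-1/2}$. A chain layer acts on the weighted vector by disjoint blocks

$$\begin{pmatrix}1-\delta&\delta e^{-\lambda}\\ \delta e^{\lambda}&1-\delta\end{pmatrix}.$$

Their norm is

$$\delta\cosh\lambda+[(1-\delta)^2+\delta^2\sinh^2\lambda]^{1/2}\le1+2\delta\lambda^2.$$

Holes do not change the thread labels, and stopping only reduces the norm. The weighted $\ell^2$ norm thus stays below $C$ for time $5\tau$. It follows that $\mu(\pm(W-1))\le Ce^{-W/\sqrt\tau}$, so the walk stops early with probability at most $C\tau e^{-n^4}$.

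On that event, follow thread $\pm W$ to the chosen level. By (4), this changes $F$ by at most $C(\tau\mathcal E_b)^{1/2}$. Its contribution to the mean is negligible, which proves the claim.

*Step 3.* Choose calm windows two rows above and two rows below $b$. Let $f^+$ and $f^-$ be the respective approximate constants from Step 1. By Step 2, a clean leg within distance one of $b$ has $QF$ close to $f^+$ if its chain is even, and close to $f^-$ if it is odd. Applying Step 2 to a clean leg on an even chain in the lower window shows that $f^-$ is close to $f^+$. Every error is at most $Cn^{-1/2}\mathcal E_b^{1/2}$. ∎

We can now close the induction. For each good cell, let $f(b)$ be the value of $QF$ at one of its clean legs. Then $f$ tends to zero at infinity, and $|f(b)-f(b')|\le\theta_b$ for neighboring good cells.

Let $b(i)$ be the cell of $i\in T$. Call $i$ *exceptional* if it is not clean, if $b(i)$ is bad, or if some cluster separates $b(i)$ from infinity.

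Admissibility keeps the other legs of $T$ from lying ahead of $i$ in its rectangle. By (2), that rectangle contains an active dimer coin with probability at most $C\eta W\tau\le C/n$. The other two possibilities require a bad cell $z$ with $\rho_z\ge|z-b(i)|$. By (5), this has probability at most $Cn^{-4}$. So $i$ is exceptional with probability at most $C/n$.

Independently of the coins, draw a nearest-neighbor path $\gamma_i$ of cells from $b(i)$ to infinity, following a ray in a uniformly random direction. It visits $z$ with probability at most $C(1+|z-b(i)|)^{-2}$. Put $\Theta(z)=\sum_i\Pr(z\in\gamma_i)$. Summation over $\mathbb Z^3$ and sparsity give

$$\|\Theta\|_2^2\le C\sum_{i,i'\in T}\frac1{1+|b(i)-b(i')|}\le Cm.$$

We use Kesten's boundary lemma [18]. Let a finite subset of $\mathbb Z^3$ be connected in the sup-norm sense. Consider the points at distance one from it that can be joined to infinity by a nearest-neighbor path avoiding it. These points form a nearest-neighbor connected set.

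For a cluster, this exterior boundary consists of good cells. If $i$ is not exceptional, we may therefore divert $\gamma_i$ around each cluster it meets. After erasing loops, we obtain a path of good cells in which every cell is within $\rho_z$ of some $z\in\gamma_i$. By Lemma 4, $QF(i)$ is at most twice the sum of $\theta$ along this path. Averaging over the rays gives

$$\sum_{i\ \text{not exceptional}}QF(i)\le2\sum_b\theta_bA(b),\qquad A(b)=\sum_z\Theta(z)1_{\{|z-b|\le\rho_z\}}.$$

Minkowski's inequality and (5) yield

$$\mathbf E\|A\|_2\le\|\Theta\|_2\sum_{u\in\mathbb Z^3}\sup_z\mathbf P(\rho_z\ge|u|)^{1/2}\le Cm^{1/2}.$$

For exceptional legs we use $QF\le1$. Combining Lemma 2, (7) and Cauchy–Schwarz, we find

$$r\le C/n+Cn^{-1/2}\le p/2.$$

Lemma 1 now proves the Proposition. ∎

**Magnetization and spin gap**.- Let $H_\Lambda$ be the Hamiltonian of an $L\times L$ box with all outside spins fixed up in the rotated frame. Let $\Omega$ be the all-up state, which in the original frame is the stripe state with $S^z_{\rm tot}=0$.

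In this sector, $H_\Lambda$ is irreducible with nonpositive off-diagonal elements. Its lowest state $\psi$ is therefore unique and overlaps $\Omega$. Apply (1) and (3) to a single leg at time zero in the box $\Lambda\times(-\beta,\beta)$. Letting $\delta\to0$ and then $\beta\to\infty$, we obtain

$$\langle\psi|S^z_u|\psi\rangle\ge(1-p)/2\quad\text{for every }u\in\Lambda.\tag{8}$$

Let $e(h)$ be the ground-state energy of $H-hM$ on the torus, and restore the energy units. The operators $H$ and $H_\Lambda$ differ by at most $C|J_1|L$ in norm, and the singlet ground state of $H$ lies in the sector of $\psi$. Using $\psi$ as a trial state gives

$$e(0)-h\langle M\rangle_h\le e(h)\le e(0)+C|J_1|L-\tfrac12(1-p)hL^2.\tag{9}$$

Hence $m_s\ge(1-p)/2\ge\frac12-\eta^{1/100}$.

In the rotated frame, every bond has the form $-\sum_aJ^aS^a_iS^a_j$ with $J^z\ge|J^x|,|J^y|$. By the quantum Lee–Yang theorem [19], the partition function $Z(h)$ has only imaginary zeros. It is even and entire of order one, so

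$$Z(h)/Z(0)=\prod_j(1+h^2/\zeta_j^2)\le\exp\Big(h^2\sum_j\zeta_j^{-2}\Big)$$

with real $\zeta_j$, as in Ref. [20]. At zero temperature this becomes

$$e(h)\ge e(0)-\tfrac12\chi h^2,\qquad\chi=2\sum_{j\ne0}\frac{|\langle j|M|0\rangle|^2}{e_j-e_0}.\tag{10}$$

Choose $h$ to be a sufficiently large constant times $|J_1|/L$. Then (9) and (10) give $\chi\ge cL^3/|J_1|$.

On the other hand, $M|0\rangle$ is a triplet, and $M$ commutes with all chain bonds. Therefore

$$\chi\le\Delta_L^{-2}\langle0|[M,[H,M]]|0\rangle\le CJ_3L^2/\Delta_L^2.\tag{11}$$

The two bounds on $\chi$ give $\Delta_L^2\le CJ_3|J_1|/L$. This proves the Theorem. ∎

For the Corollary, recall that a sufficiently weak, periodic, finite-range perturbation of decoupled gapped units with unique ground states retains a volume-independent gap on periodic boxes [21]. This applies to the dimers when $|J_1|/J_3$ is small. Concavity of $e(h)$ and (10) give $\langle M\rangle_h\le2\chi h$, so (11) implies $m_s=0$ there. The Theorem covers large ratios. ∎

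**Discussion and Conclusions**.- We have proved that the singlet phase of the CaCuGe₂O₆ model ends at a finite ferromagnetic coupling, and that sufficiently strong chains order in stripes with almost the full moment. Spin one half is no obstacle: a strong ferromagnetic chain spreads the effective walk over many sites between dimer jumps, which makes its return improbable.

The dimer couplings entered the Proposition only through upper and lower bounds. The site-by-site estimate (8) therefore also holds for arbitrary, nonperiodic dimer couplings between $J_3/2$ and $J_3$.

Several questions remain open. Our constant $\eta_0$ is extremely small, so the location $J_1\simeq-0.93J_3$ of the transition, and the position of the compound relative to it, still rest on QMC [3,4]. We have not shown that there is only one transition for $J_1<0$, and we have not treated $J_1>0$ or a uniform field. Our order parameter is the field-selected moment, and we do not bound the structure factor of the finite-volume singlet. Finally, the exponent $1/100$ is not optimized; spin-wave theory suggests $1/2$.

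## References

1. Ch. Rüegg *et al.*, Phys. Rev. Lett. **100**, 205701 (2008).
2. Y. Sasago *et al.*, Phys. Rev. B **52**, 3533 (1995).
3. R. Valentí, T. Saha-Dasgupta and C. Gros, arXiv:cond-mat/0202310.
4. Y.-Z. Huang *et al.*, arXiv:1606.02069.
5. F. J. Dyson, E. H. Lieb and B. Simon, J. Stat. Phys. **18**, 335 (1978); T. Kennedy, E. H. Lieb and B. S. Shastry, *ibid.* **53**, 1019 (1988).
6. E. R. Speer, Lett. Math. Phys. **10**, 41 (1985).
7. N. Chadha, T. Wang, P. A. Nosov, M. G. Scheer and E. Khalaf, arXiv:2611.03241.
8. A. Mishra and A. Senthilkumar, arXiv:2612.23527.
9. OpenAI, *Spontaneous magnetization in the quantum Heisenberg ferromagnet*, preprint (September 2026), github.com/openai/math.
10. E. Lieb and D. Mattis, J. Math. Phys. **3**, 749 (1962).
11. B. Tóth, Lett. Math. Phys. **28**, 75 (1993); M. Aizenman and B. Nachtergaele, Commun. Math. Phys. **164**, 17 (1994); D. Ueltschi, J. Math. Phys. **54**, 083301 (2013).
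12. J. Borcea, P. Brändén and T. M. Liggett, J. Amer. Math. Soc. **22**, 521 (2009).
13. M. Dereziński, F. Liang and M. W. Mahoney, Adv. Neural Inf. Process. Syst. **33** (2020).
14. D. A. Freedman, Ann. Probab. **3**, 100 (1975).
15. B. Ráth, Electron. Commun. Probab. **20**, no. 3 (2015).
16. J.-C. Mourrat and F. Otto, J. Funct. Anal. **270**, 201 (2016).
17. E. B. Davies, Amer. J. Math. **109**, 319 (1987).
18. H. Kesten, *Aspects of first passage percolation*, Lecture Notes in Math. **1180** (1986), Lemma 2.23; Á. Timár, Proc. Amer. Math. Soc. **141**, 475 (2013).
19. M. Suzuki and M. E. Fisher, J. Math. Phys. **12**, 235 (1971).
20. C. M. Newman, Commun. Math. Phys. **41**, 1 (1975).
21. D. A. Yarotsky, Commun. Math. Phys. **261**, 799 (2006).
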